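# Dense rational points on Voisin's Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct strict Calabi–Yau manifolds over ℚ with geometric Picard number one and Zariski dense rational points. They are varieties of $r$-planes in cubic hypersurfaces, for every $r\ge2$. We also prove potential density for the variety of lines of every smooth cubic fourfold over a number field. One step of that proof yields Zhang's dense orbit conjecture for polarized endomorphisms over number fields.

## 1. Introduction

A variety over a number field is *potentially dense* if its rational points over some finite extension are Zariski dense. Smooth projective varieties with trivial canonical bundle are conjectured to be potentially dense [Ca].

Let $V$ be a ℚ-vector space of dimension $\binom{r+3}{2}$, let $Y\subset\mathbb P(V)$ be a general cubic, and let $X=F_r(Y)$ be its variety of $r$-planes. Voisin [Vo] showed that $K_X$ is trivial and constructed a dominant rational map $\Psi:X\dashrightarrow X$. For $r=1$, $X$ is a hyperkähler fourfold [BD]. For $r\ge2$ it has Picard number one and is a *strict Calabi–Yau manifold*: it is simply connected and has no holomorphic forms of intermediate degree [DM], [Bai, §1.1]. Its dimension is $11, 24, 45,\dots$

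### Previous results

Potential density is known for several classes of fibred varieties, all of Picard number at least two:

- elliptic K3 surfaces [BT];
- certain Calabi–Yau manifolds with abelian or elliptic fibrations [BHPT], [Su];
- hyperkähler manifolds of the known types with a rational Lagrangian fibration [Go].

In Picard number one, Amerik and Voisin [AV] proved it for $F_1(Y)$ when $Y$ lies outside a thin set. Amerik, Bogomolov and Rovinsky [ABR] gave a second proof. Both proofs assume $\operatorname{Pic}X=\mathbb Z$, and Amerik [Am3] suggested that this hypothesis should be removable. Whether $\Psi$ has an algebraic point with dense orbit was left open in [ABR] and [Am3]. To our knowledge, no strict Calabi–Yau manifold of Picard number one was known to be potentially dense.

### New results

**Theorem 1.** *Let $r\ge2$.*

*(a) Let $K$ be a number field. For all cubic forms over $K$ outside a thin set, $\Psi$ has an algebraic point with Zariski dense orbit. In particular $F_r(Y)$ is potentially dense.*

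*(b) Fix an $r$-plane $E_*$ over ℚ. The lattice of integral cubic forms vanishing on $E_*$ contains a congruence class with the following property. For all its members outside a proper Zariski closed subset, $X=F_r(Y)$ is a strict Calabi–Yau manifold of geometric Picard number one, and the orbit of $E_*$ is Zariski dense. In particular $X(\mathbb Q)$ is Zariski dense.*

Thus (a) covers 100% of integral cubics, and (b) a positive proportion of those containing $E_*$. We do not prove potential density for every smooth $F_r(Y)$ when $r\geq2$. For $r=1$ we do.

**Theorem 2.** *(a) For every smooth cubic fourfold $Y$ over a number field, $F_1(Y)$ is potentially dense.*

*(b) For every $Y$ over $\overline{\mathbb Q}$ in a nonempty Zariski open set of cubic fourfolds, $\Psi$ has an algebraic point with Zariski dense orbit.*

The proof also gives the following statement, conjectured by Zhang [Zh]. Previously known cases include abelian varieties [GS], smooth surfaces and $(\mathbb P^1)^N$ [Xi].

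**Theorem 3.** *Let $\psi$ be an endomorphism of an irreducible projective variety over $\overline{\mathbb Q}$, with $\psi^*L\cong L^{\otimes q}$ for some ample $L$ and some $q>1$. Then some algebraic point has Zariski dense orbit.*

### Method

Bai [Bai, §2.1] expands the Voisin construction to first order at a fixed point, finds the eigenvalues $1$ and $-2$, and deduces that

$$\Psi^*\omega=(-2)^{r+1}\omega\qquad(\omega\in H^0(X,K_X)).\tag{1}$$

We carry out this expansion along an orbit of period $2r+3$, and show that the eigenvalues there have full symmetric Galois group. By (1), their product is not a root of unity. Together these facts give multiplicative independence, which is the criterion of [ABR] for a dense orbit. Formula (1) also controls the $p$-adic small divisors uniformly, and this gives Theorem 1(b).

For Theorem 2, we use Hilbert irreducibility to make orbit closures totally invariant. The eigenvalues of $\Psi^*$ on cohomology then force them to be all of $X$.

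## 2. A periodic orbit

Put $k=r+1$ and $N=k(k^2+2)/3$. Let $B$ be the space of symmetric trilinear forms on $V$. For $T\in B$ let
$$X_T=\{E\in \mathrm{Gr}(k,V):T|_E=0\}.$$
Call $E\in X_T$ *regular* if both of the following hold:

- the map $V/E\to\operatorname{Sym}^2E^*$, $v\mapsto T(v,\cdot,\cdot)$, is surjective, so that its kernel is $H/E$ with $\dim H=k+1$;
- $T|_H\ne0$.

The cubic on $H$ is then $h^2\ell$, where $E=\ker h$, and by definition $\Psi(E)=\ker\ell$. At a regular point, $X_T$ is smooth of dimension $N$ and $\Psi$ is a morphism. This holds in families over $\mathbb Z[1/6]$.

Until the end of §5, assume $k\ge3$. Let $B^\circ\subset B$ be a nonempty $\mathrm{GL}(V)$-stable open set, defined over ℚ, on which $X_T$ is a strict Calabi–Yau manifold of Picard number one and (1) holds. Put
$$m=2k+1,\qquad n=\binom k2 .$$
Then $\dim V=m+n$. Choose a basis $e_a$ ($a\in\mathbb Z/m$), $u_1,\dots,u_n$ of $V$.

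Call a triple of integers $a\le b\le c\le a+k$ *admissible* if $b<a+k$. Let $\mathcal T\subset B$ be the linear space defined by
$$T(e_a,e_b,e_c)=0\quad\text{for all admissible }(a,b,c).\tag{2}$$
Put $E_a=\langle e_a,\dots,e_{a+k-1}\rangle$ and $H_a=E_a+E_{a+1}$. By (2), the cubic on $H_a$ is a multiple of $x_ax_{a+k}^2$, where the $x_a$ are the coordinates dual to the $e_a$.

Let $\mathcal T^\circ\subset\mathcal T$ be the open set where all the $E_a$ are regular. There $\Psi(E_a)=E_{a+1}$. Let $\chi_T$ be the characteristic polynomial of $d\Psi^m$ at $E_0$.

**Proposition 4.** *The set $\mathcal T^\circ$ is nonempty, $\chi_T$ has Galois group $S_N$ over $\mathbb C(\mathcal T)$, and $\mathrm{GL}(V)\cdot\mathcal T$ is dense in $B$.*

The proof occupies §§3–4.

## 3. The first-order expansion

Let $\zeta$ be a primitive $m$-th root of unity, and put $t_\alpha=\zeta^\alpha$ for $1\le\alpha\le n$. Take parameters $q_{\alpha d}$ for $1\le d\le k$, and put $q_{\alpha0}=0$. Define $T(q)$ by
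$$T(e_a,e_{a+k},e_{a+k})=1,\qquad T(u_\alpha,e_a,e_{a+d})=t_\alpha^aq_{\alpha d}\quad(1\le d\le k),$$
with value zero on all other unordered triples of basis vectors. This is well defined because $m=2k+1$. The form $T(q)$ lies in $\mathcal T$ and is invariant under
$$\tau:\ e_a\mapsto e_{a+1},\quad u_\alpha\mapsto t_\alpha^{-1}u_\alpha .$$

We will use the following observation several times.

**(V)** Consider a square matrix with columns $\alpha=1,\dots,n'$, whose rows fall into groups indexed by distinct values of $d$. Suppose group $d$ consists of the rows $(t_\alpha^iq_{\alpha d})_\alpha$ for $n_d\le m$ consecutive integers $i$. Then the determinant is a nonzero polynomial in $q$.

Indeed, cut the columns into intervals of lengths $n_d$. Set $q_{\alpha d}=1$ on the interval belonging to $d$, and $q_{\alpha d}=0$ elsewhere. The matrix becomes block diagonal, with invertible Vandermonde blocks.

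For $0\le b<k$, the bilinear form $T(e_{b-k},\cdot,\cdot)|_{E_0}$ has the single nonzero entry $(b,b)$. Hence the $E_a$ are regular exactly when
$$\Delta(q)=\det\big(t_\alpha^iq_{\alpha d}\big)\ne0,$$
where the rows are indexed by $1\le d\le k-1$ and $0\le i\le k-1-d$. By (V), $\Delta\not\equiv0$. So $\mathcal T^\circ\ne\emptyset$.

Suppose $\Delta(q)\neq0$, and suppose vectors $e_a+\varepsilon\xi_a$ ($a\in\mathbb Z$) satisfy (2) modulo $\varepsilon^2$. They define tangent vectors to $X_T$ at the points $E_a$, and $d\Psi$ sends each to the next. We look for solutions of the form
$$\xi_a=z^a\tau^a\xi_0,\qquad \xi_0=\sum_{l\ne0}v_le_l+\sum_\alpha w_\alpha u_\alpha,\qquad z\in\mathbb C^*.$$
A solution with $w\ne0$ gives an eigenvector of $d\Psi^m$ with eigenvalue $z^m$.

By $\tau$-invariance, it suffices to consider admissible triples starting at $0$. Put $s_\alpha=z/t_\alpha$ and
$$R_{ij}=\sum_\alpha w_\alpha\big(t_\alpha^iq_{\alpha j}+s_\alpha^iq_{\alpha,i+j}+s_\alpha^{i+j}q_{\alpha i}\big).$$
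The equations $T(\xi_a,e_b,e_c)+T(e_a,\xi_b,e_c)+T(e_a,e_b,\xi_c)=0$ are as follows.

| Triple | Equation |
|---|---|
| $(0,0,0)$ | $3v_{-k}=0$ |
| $(0,i,i)$, $0<i<k$ | $v_{i-k}+R_{i0}=0$ |
| $(0,0,j)$, $0<j<k$ | $z^jv_{k+1-j}+R_{0j}=0$ |
| $(0,0,k)$ | $z^kv_1+2v_k+R_{0k}=0$ |
| $(0,i,k)$, $0<i<k$ | $z^iv_{k-i}+R_{i,k-i}=0$ |
| $(0,i,i+j)$, $i,j\ge1$, $i+j<k$ | $R_{ij}=0$ |

The first four lines determine $v$ from $w$. Substitute into the last two, using $R_{0j}=2\sum w_\alpha q_{\alpha j}$. We obtain $C(z)w=0$, where $C(z)$ is an $n\times n$ matrix with rows $(i,j)$, $i,j\ge1$, $i+j\le k$. Dropping the column index $\alpha$, its entries are
$$C_{ij}=t^iq_j+s^iq_{i+j}+s^{i+j}q_i-\frac{2}{z}\,\delta_{i+j,k}\,q_{i+1}+\frac4{z^2}\,\delta_{i,k-1}\,q_1.\tag{3}$$

The term of highest degree in $z$ in row $(i,j)$ is $s^{i+j}q_i$. The term of lowest degree is

- $t^iq_j$, if $i+j<k$;
- $-2z^{-1}q_{i+1}$, if $i+j=k$ and $i\le k-2$;
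- $4z^{-2}q_1$, if $i=k-1$.

Since $\sum(i+j)=(k^3-k)/3=N-k$, we get
$$P(z,q):=z^k\det C(z)=\epsilon\,\Delta\, z^N+\dots\pm2^k\Delta,\tag{4}$$
where $\epsilon$ is a root of unity. We have proved:

**Lemma 5.** *If $\Delta(q)\ne0$ and $P(z,q)=0$, then $z^m$ is a root of $\chi_{T(q)}$.*

## 4. The Galois group

Rado's theorem [Ra] states that subspaces $W_1,\dots,W_n$ of a vector space have linearly independent representatives if and only if $\dim\sum_{\alpha\in J}W_\alpha\ge|J|$ for all $J$.

**Lemma 6.** *Let $D(z,q)$ be an $n\times n$ determinant whose $\alpha$-th column is linear in its own block of variables $q_\alpha$, with coefficients in $\mathbb C[z^{\pm1}]$. Let $W_\alpha(z)$ be the space of values of that column, and put $\operatorname{rk}_zJ=\dim\sum_{\alpha\in J}W_\alpha(z)$. Assume:*

*(i) $\operatorname{rk}_zJ\ge|J|$ for all $J$ and all $z\in\mathbb C^*$;*

*(ii) $\operatorname{rk}_zJ>|J|$ for general $z$ and all proper nonempty $J$.*

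*Then $D$ is irreducible in $\mathbb C[z^{\pm1},q]$.*

*Proof.* In a factorization of $D$, each block occurs in exactly one factor. A factor involving no block has no zero in $\mathbb C^*$, by (i) and Rado's theorem. So it is a unit.

Suppose the blocks $\alpha$ and $\beta$ occur in different factors. Fix a general $z$. Choose general vectors $v_\gamma\in W_\gamma$, which form a basis. Choose further general vectors $\sum a_\gamma v_\gamma\in W_\alpha$ and $\sum b_\gamma v_\gamma\in W_\beta$. Substituting these in columns $\alpha$ and $\beta$, separately and together, the factorization gives
$$a_\alpha b_\beta-a_\beta b_\alpha=a_\alpha b_\beta .$$
By (ii), Rado's condition still holds when $W_\beta$ is replaced by a second copy of $W_\alpha$. So $a_\beta\ne0$, and likewise $b_\alpha\ne0$. This is a contradiction. ∎

Let $P'$ be the result of setting $q_{\alpha,k-1}=0$ in $P$ for all $\alpha$.

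**Lemma 7.** *The polynomial $P'$ has degree $N-1$ in $z$. Its order at $z=0$ is $1$ if $k\ge4$, and $2$ if $k=3$. It is irreducible in $\mathbb C[z^{\pm1},q]$.*

*Proof.* **Extreme terms.** Only one of the highest terms changes: that of row $(k-1,1)$ becomes $s^{k-1}q_k$. The highest terms now form groups as in (V), of sizes $k-1,\dots,2,1$, in the variables $q_1,\dots,q_{k-2},q_k$.

Only one of the lowest terms changes: that of row $(k-2,2)$ becomes $t^{k-2}q_2$ if $k\ge4$, and $sq_3$ if $k=3$. Again (V) applies. This gives the degree and the order.

It remains to check the hypotheses of Lemma 6. Let $\rho\geq1$ be the number of distinct values $t_\alpha$ with $\alpha\in J$, and put $\mu=\lceil n/m\rceil$. Then $|J|\le\rho\mu$. We have $\mu=1$ for $k\le5$, $\mu=2$ for $k=6$, and always $\mu\le(k+3)/4$. Hence $\mu<k/2$ for all $k\geq3$, and $\mu\le(k-2)/2$ for $k\ge4$.

**Condition (ii).** Divide each row by its highest power of $z$ and let $z\to\infty$. The resulting Vandermonde blocks show that, for general $z$,
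$$\operatorname{rk}_zJ\ge\sum_{e=1}^{k-1}\min(\rho,e).$$
If $\rho\ge k-1$, this sum equals $n$. Otherwise $\min(\rho,e)\ge\rho e/(k-1)$, so the sum is at least $\rho k/2>|J|$.

**Condition (i) for $k=3$.** Order the rows $(1,1),(1,2),(2,1)$. The coefficient vector of $q_3$ is $(0,s,s^2-2/z)$. It is nonzero, and its three values span a plane. The coefficient vector of $q_1$ has first entry $t+z^2t^{-2}$. This vanishes for at most one $t_\alpha$, since the $t_\alpha^3$ are distinct. Condition (i) follows.

**Condition (i) for $k\ge4$.** Fix $z\in\mathbb C^*$. Let $\mathcal A$ be the space of row vectors $\eta=(\eta_{ij})$ annihilating $\sum_{\alpha\in J}W_\alpha(z)$. Let $F_d(t)$ be the coefficient of $q_d$ in $\sum\eta_{ij}C_{ij}$. For $\eta\in\mathcal A$ and $d\ne k-1$, it vanishes at $\rho$ distinct values of $t$.

Call $i+j$ the *level* of $\eta_{ij}$. Let $\mathcal A_l\subset\mathcal A$ consist of the vectors supported in levels at most $l$. Put $a_l=\dim\mathcal A_l/\mathcal A_{l-1}$, so that $a_l\le l-1$. By (3),
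$$F_k=\sum_{i=1}^{k-1}\eta_{i,k-i}\,s^i-\frac2z\,\eta_{k-1,1}.$$
Hence $a_k\le k-1-\min(\rho,k-2)$, and $a_k=0$ if $\rho\ge k$. For $\eta\in\mathcal A_{k-1}$ and $d\le k-2$,
$$F_d=\sum_{i=1}^{k-1-d}\eta_{id}\,t^i+\sum_{i=1}^{d-1}\eta_{i,d-i}\,s^i+\sum_{j=1}^{k-1-d}\eta_{dj}\,s^{d+j}.\tag{5}$$
For $\eta\in\mathcal A_d$ only the middle sum remains. So $a_d\le d-1-\min(\rho,d-1)$ for $2\le d\le k-2$.

If $\rho\le k-1$, these bounds give
$$\operatorname{rk}_zJ=\sum_{l=2}^k(l-1-a_l)\ge\sum_{e=1}^{k-2}\min(\rho,e)\ge\frac{\rho(k-2)}2\ge|J|.$$

If $\rho\ge k$, then $\dim\mathcal A=a_{k-1}$. The exponents of $t$ in (5) are distinct and lie in $[1-k,\,k-1-d]$. So $F_d$ vanishes identically when $d>2k-2-\rho$, and then $\eta_{d,k-1-d}=0$. Therefore
$$\dim\mathcal A\le\max(0,\,2k-2-\rho).$$
The $t_\alpha$ take $\min(n,m)\ge2k-2$ distinct values in all, so the right side is at most $n-|J|$. This proves (i). ∎

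**Lemma 8.** *The Galois group of $P$ over $\mathbb C(q)$ is $S_N$.*

*Proof.* Expand along the last column:
$$P=\sum_{d=1}^kq_{nd}A_d(z),$$
where the $A_d$ depend on the first $n-1$ blocks. By Lemma 7 and Gauss's lemma, for general values of these blocks the $A_d$ with $d\ne k-1$ have no common zero in $\mathbb C^*$. By (V), the coefficient of $q_{n,k-1}$ in $\Delta$ is nonzero. So by (4), $A_{k-1}$ has degree $N$ and $A_{k-1}(0)\neq0$.

Give the first $n-1$ blocks general rational values. Viewed as binary forms of degree $N$, the $A_d$ have no common zero. They define a morphism
$$\phi=[A_1:\dots:A_k]:\mathbb P^1\to\mathbb P^{k-1}$$
over $\mathbb Q(\zeta)$. By Lemma 7, its scheme-theoretic fibre over the $(k-1)$-st coordinate point is $[0]+[\infty]$ if $k\ge4$, and $2[0]+[\infty]$ if $k=3$.

Let $\delta$ be the degree of $\phi$ onto its image. It divides $N$ and is at most the length of this fibre. If $k=3$, then $N=11$, so $\delta=1$.

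Suppose $k\ge4$ and $\delta=2$. The covering involution exchanges $0$ and $\infty$, so it has the form $z\mapsto\gamma/z$. It is unique, so $\gamma\in\mathbb Q(\zeta)$. The product of the roots of $A_{k-1}$ is then $\gamma^{N/2}$. By (4), this product is $2^k$ times a root of unity. Since $m$ is odd, $2$ is unramified in $\mathbb Q(\zeta)$, and so $N/2$ divides $k$. This is impossible, because $N/2>k$.

Thus $\phi$ is birational onto a curve of degree $N$. The monodromy group of the hyperplane sections of an irreducible complex curve of degree $N$ is $S_N$ [ACGH, Ch. III, §1]. So the specialized polynomial has group $S_N$, and hence so does $P$. ∎

*Proof of Proposition 4.* The roots $z_1,\dots,z_N$ of $P$ have distinct $m$-th powers. Indeed, if $z_1/z_2$ were constant, the transposition $(1\,3)$ would give $z_1=z_3$. By Lemma 5, the $z_j^m$ are therefore all the roots of $\chi_{T(q)}$. So $\chi_T$ has group $S_N$ on this subfamily, and hence on $\mathcal T$.

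In particular $\chi_T(1)\ne0$ for general $T\in\mathcal T^\circ$. By the implicit function theorem, every $T'\in B(\mathbb C)$ near such a $T$ has a periodic orbit $(E'_a)$ near $(E_a)$.

Consecutive members of this orbit meet in codimension one. So $E'_{a-k+1}\cap\dots\cap E'_a\ne0$. This intersection is spanned by a vector $e'_a$ near $e_a$, and $E'_a=\langle e'_a,\dots,e'_{a+k-1}\rangle$. The relations $\Psi(E'_a)=E'_{a+1}$ say that $T'$ satisfies (2) in the basis $e'_a,u_\alpha$. Thus $T'\in\mathrm{GL}(V)\cdot\mathcal T$. ∎

## 5. Proof of Theorem 1

We need a version of the criterion of [ABR] with an explicit radius. Write $|\cdot|$ for the $p$-adic absolute value and $\log$ for the $p$-adic logarithm.

**Lemma 9.** *Let $p$ be odd, and let $g\in\mathbb Z_p[[y_1,\dots,y_N]]^N$ fix $0$, with linear part $A$. Suppose that the characteristic polynomial of $A$ is irreducible modulo $p$, and that its roots $\lambda_j$ are multiplicatively independent. Put $c=|\log\det A|$.*

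*If $y\in\mathbb Z_p^N$ and $0<|y|<c/p$, then no nonzero $F\in\mathbb Z_p[[y_1,\dots,y_N]]$ vanishes on the $g$-orbit of $y$.*

*Proof.* Let $L/\mathbb Q_p$ be the unramified extension of degree $N$. The $\lambda_j$ are conjugate units of $L$, and $A$ is diagonalizable over $\mathcal O_L$. Note that $0<c<1$.

For a multi-index $I$ of degree $d\ge2$, the norm of $\lambda^I/\lambda_j$ is $(\det A)^{d-1}$. Hence
$$|\lambda^I-\lambda_j|\ \ge\ |(\det A)^{d-1}-1|\ \ge\ c\,|d-1|.\tag{6}$$

So there is a unique formal series $h(w)=w+\sum_{d\ge2}h_d(w)$ over $\mathbb Q_p$ with $h(Aw)=g(h(w))$. We claim that
$$\|h_d\|\le c^{1-d}\,|(d-1)!|^{-1}.$$
The expression $h_d(Aw)-Ah_d(w)$ is an integral combination of products of components of $h_{d_1},\dots,h_{d_l}$, with $l\ge2$ and $\sum d_i=d$. By induction it has norm at most $c^{2-d}|(d-2)!|^{-1}$. The claim now follows from (6).

In particular $\|h_d\|\le(p/c)^{d-1}$, so $h$ is an isometric bijection of the ball $|w|<c/p$. Write $y=h(w)$. The coordinate hyperplanes of an eigenbasis are Galois conjugate, and $w$ is a nonzero vector over $\mathbb Q_p$. So all coordinates of $w$ in that basis are nonzero. Therefore
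$$F(g^j(y))=\sum_Ib_I(\lambda^I)^j,$$
where $b_I\to0$, not all $b_I$ vanish, and the $\lambda^I$ are distinct.

Suppose this sum is zero for all $j\ge0$. Then $\sum b_I\varphi(\lambda^I)=0$ for every polynomial $\varphi$. By uniform approximation, the same holds for every continuous $\varphi:\mathcal O_L\to L$. Take for $\varphi$ the indicator function of a ball containing exactly one of the finitely many $\lambda^I$ with $|b_I|$ maximal. This gives a contradiction. ∎

We apply the lemma as follows. Let $p>3$, let $T\in B^\circ(\mathbb Q_p)$ be integral, and let $x\in X_T(\mathbb Z_p)$ be fixed by $\Psi^m$, with an orbit that is regular modulo $p$. Étale coordinates identify the residue disc of $x$ with $p\mathbb Z_p^N$. In these coordinates, $\Psi^m$ and the local functions on the integral model are power series over $\mathbb Z_p$. By (1),
$$\det d\Psi^m_x=(-2)^{km},\tag{7}$$
so $c$ does not depend on $T$. Since $X_T$ is irreducible, the conclusion of Lemma 9 implies that the orbit of $y$ is Zariski dense.

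*Proof of Theorem 1(a).* Let $\mathcal P\subset B\times\mathrm{Gr}(k,V)$ be the closure of $\mathrm{GL}(V)\cdot(\mathcal T^\circ\times\{E_0\})$. It is geometrically irreducible and defined over ℚ. By Proposition 4, it dominates $B$, and the characteristic polynomial of $d\Psi^m$ has group $S_N$ over $K(\mathcal P)$. The map $\mathcal P\to B$ is generically finite, because $\chi_T(1)\not\equiv0$.

Apply Hilbert irreducibility [Se, §3.3] to the Galois closure over $K(B)$ of the splitting field. For $T\in B^\circ(K)$ outside a thin set, we obtain a fixed point $x$ of $\Psi^m$ with regular orbit, defined over a number field $K'$, whose eigenvalues $\lambda_j$ have Galois group $S_N$ over $K'$.

The vectors $a\in\mathbb Z^N$ for which $\prod\lambda_j^{a_j}$ is a root of unity form a saturated $S_N$-stable subgroup. If it is nonzero, it contains $(1,\dots,1)$ or $(1,-1,0,\dots,0)$. The first case contradicts (7). In the second, $\lambda_1/\lambda_2$ lies in an abelian extension of $K'$, so it is fixed by the alternating group. This forces $\lambda_1=\lambda_3$, which is absurd. So the $\lambda_j$ are multiplicatively independent.

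By Chebotarev's theorem, there are infinitely many degree-one primes of $K'$ whose Frobenius is an $N$-cycle. Choose one at which all the data have good reduction. Now apply Lemma 9 to a point near $x$ with algebraic coordinates. ∎

*Proof of Theorem 1(b).* By Proposition 4, Hilbert irreducibility and Chebotarev's theorem, there are $T_1\in\mathcal T^\circ(\mathbb Q)$ and a prime $p>3$ such that, modulo $p$, all the $E_a$ are regular and $\chi_{T_1}$ is irreducible. Let $\Omega\subset B(\mathbb Z_p)$ be the residue class of $T_1$.

Since $\chi_{T_1}(1)$ is a unit, Hensel's lemma gives, for each $T\in\Omega$, a unique fixed point $x_T$ of $\Psi^m$ congruent to $E_0$. The point $x_T$ and its eigenvalues $\lambda_j(T)$, $j\in\mathbb Z/N$, are analytic in $T$. Number the eigenvalues so that Frobenius sends $\lambda_j$ to $\lambda_{j+1}$, and put
$$D(T)=\det\big(\log\lambda_{i+j}(T)\big)=\pm\prod_{\theta^N=1}\ \sum_j\theta^j\log\lambda_j(T).$$
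If $D(T)\ne0$, the eigenvalues are multiplicatively independent: apply $\log$ and the powers of Frobenius to a relation.

We claim that no factor of $D$ vanishes identically on the polydisc $\Omega\cap\mathcal T$. For $\theta=1$, the factor is $km\log2\ne0$ by (7). For the other factors, consider the space
$$\Big\{a\in\overline{\mathbb Q}_p^{\,N}:\ \sum a_j\,d\lambda_j/\lambda_j=0\Big\}.$$
It is $S_N$-stable by Proposition 4, and it contains $(1,\dots,1)$ by (7). It is not the whole space, because the $\lambda_j$ are nonconstant. So it is the line spanned by $(1,\dots,1)$, which proves the claim. Hence $D\not\equiv0$.

Consider the pairs $(T,y)$ with $T\in\Omega$ and $y\in X_T(\mathbb Z_p)$ such that
$$D(T)\ne0,\qquad 0<|y-x_T|<c/p .$$
They form a nonempty $p$-adic open subset of the incidence variety. For each such pair with $T\in B^\circ$, Lemma 9 shows that the orbit of $y$ is dense.

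Fix one $y$ that occurs, and move it to $E_*$ by an element of $\mathrm{GL}(V)(\mathbb Z_p)$. We obtain a nonempty $p$-adic open set of integral forms vanishing on $E_*$. It contains a congruence class. Finally, $B^\circ$ meets the space of forms vanishing on $E_*$, because it is $\mathrm{GL}(V)$-stable. ∎

## 6. Totally invariant orbit closures

Let $\psi$ be a dominant rational self-map of a geometrically integral projective variety $X$ over a number field $K$. Let $X'$ be a nonempty smooth affine open set on which $\psi$ is defined and étale. We use the standard $p$-adic uniformization theorem ([Am2], [BGT], [Po]; see also [Xi, §3]).

> After enlarging $K$, there are a place $v\mid p$, an iterate $g=\psi^s$, and a closed polydisc $\mathcal U\subset X'(\overline K_v)$ of dimension $\dim X$, defined over $K_v$, with the following properties. The $\psi$-orbits of points of $\mathcal U$ stay in $X'$, and $g(\mathcal U)\subset\mathcal U$. For $x\in\mathcal U$ and $F$ regular on $X'$, the function $j\mapsto F(g^j(x))$ is given by a power series converging on $\mathbb Z_p$.

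Fix an embedding $\overline K\subset\overline K_v$. The next argument is modelled on Néron's proof of his specialization theorem. Hilbert irreducibility is also combined with $p$-adic open sets in [Xi].

**Proposition 10.** *Every nonempty Zariski open subset of $X$ contains an algebraic point $y\in\mathcal U$ with the following property. For every irreducible subvariety $\Sigma\subset X_{\overline K}$ through $y$, the Zariski closure $W$ of $\bigcup_{j\ge0}g^j(\Sigma)$ is irreducible, and*
$$\deg(g|_W)=\deg g .$$

*Proof.* **Irreducibility.** This holds for any algebraic $y\in\mathcal U$. Suppose $F_1F_2$ vanishes on $W\cap X'$. Convergent power series on $\mathbb Z_p$ form a domain. So for each $x\in\Sigma\cap\mathcal U$, one of the $F_i$ vanishes on the whole orbit of $x$. The set $\Sigma\cap\mathcal U$ is Zariski dense in $\Sigma$, so the same $i$ works for a Zariski dense set of $x$. Then $F_i$ vanishes on $W\cap X'$.

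**Choice of $y$.** Put $d=\deg g$. Choose a dominant rational map $\pi:X\dashrightarrow\mathbb A^{\dim X}$ over $K$. Choose nonempty open sets over $K$ such that both maps in
$$X_2\xrightarrow{\ g\ }X_1\xrightarrow{\ \pi\ }O\subset\mathbb A^{\dim X}$$
are finite étale, with $X_1$ inside the prescribed open set.

The image under $\pi g$ of $\mathcal U\cap X_2(K_v)$ is nonempty and open in $O(K_v)$. The complement of a thin subset of $O(K)$ is $v$-adically dense [Se, §3.5]. So there is $y'\in\mathcal U\cap X_2(K_v)$ lying over a point of $O(K)$ whose fibre in $X_2$ is irreducible. Put $y=g(y')$. Both points are algebraic, and
$$[K(y'):K(y)]=d.$$

**The case $\Sigma=\{y\}$.** Let $Z$ be the closure of the orbit of $y$. It is defined over $K(y)$. The points $g^{p^i}(y')$ lie in $Z$ and converge $v$-adically to $y'$. So $y'\in Z$. Hence $Z$ contains all $d$ conjugates $y_1,\dots,y_d$ of $y'$ over $K(y)$. Each of them maps to $y$, and $g$ is étale at each.

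The variety $Z$ is smooth at $y$. Indeed, some $g^j(y)$ is a smooth point of $Z$. Near $y$, the scheme $g^{-j}(Z)$ is then smooth of dimension $\dim Z$ and contains $Z$, so it equals $Z$.

By the same argument, $g|_Z$ is étale at each $y_i$. So $\deg(g|_Z)\ge d$. The reverse inequality holds because a smooth point of $X$ has at most $d$ preimages at which $g$ is étale.

**The general case.** We have $Z\subset W$, and $g$ is étale at the generic point of $Z$. Near that point, $g^{-1}(W)$ is reduced of pure dimension $\dim W$, contains $W$, and has the same multiplicity along $Z$ as $W$. So it equals $W$ on a neighbourhood of that point.

A general $z\in Z$ has $d$ preimages in this neighbourhood, and $g|_W$ is étale at each of them. Hence $\deg(g|_W)=d$. ∎

*Proof of Theorem 3.* Let $X$ be the variety, take $y$ as in Proposition 10, and let $Z$ be the closure of its $g$-orbit. The projection formula gives $\deg(g|_Z)=q^{s\dim Z}$ and $\deg g=q^{s\dim X}$. These are equal, so $Z=X$. ∎

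## 7. Proof of Theorem 2

Let $Y$ be any smooth cubic fourfold over $\overline{\mathbb Q}$. Then $X=F_1(Y)$ is a smooth hyperkähler fourfold [BD]. Let $\sigma$ be its symplectic form, $h$ the Plücker class, and $X^\circ$ the set of regular points.

A non-regular line is either of the second type or contained in a plane of $Y$. Lines of the second type form a set of dimension at most two [CG, §7]. There are only finitely many planes in $Y$: each gives a Lagrangian $\mathbb P^2\subset X$, whose normal bundle $\Omega_{\mathbb P^2}$ has no sections. So $X\setminus X^\circ$ has codimension at least two.

**Lemma 11.** *The map $\Psi$ is étale on $X^\circ$ and has degree $16$. If $g=\Psi^s$, there is no irreducible $g$-invariant hypersurface $W$ with $\deg(g|_W)=\deg g$.*

*Proof.* Removing a subset of codimension at least two does not change $H^2$. So $\Psi^*$ acts on $H^2(X,\mathbb Q)$. The same holds for the total space over a small ball of smooth cubics, so this action is locally constant in $Y$.

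For very general $Y$, we have $\Psi^*h=7h$ and $\Psi^*\sigma=-2\sigma$ [Am1], [Vo], and the primitive Hodge structure is irreducible. So for every smooth $Y$, $\Psi^*$ acts by $7$ on $h$ and by $-2$ on the primitive part. In particular $\Psi^*\sigma=-2\sigma$, which gives the first assertion.

The complement of the set $X_s$ of points $x$ with $x,\dots,\Psi^{s-1}(x)\in X^\circ$ therefore has codimension at least two. The map $g:X_s\to X$ is étale, so every component of $g^{-1}(W)$ is reduced and dominates $W$. If $\deg(g|_W)=\deg g$, then $W$ is the only component. Thus $(\Psi^*)^s[W]=[W]\ne0$. This contradicts the fact that the eigenvalues of $\Psi^*$ are $7$ and $-2$. ∎

**Lemma 12.** *There are a smooth projective family of surfaces $\mathcal S\to M$ over a smooth irreducible $\overline{\mathbb Q}$-variety, and a dominant morphism $u:\mathcal S\to X$, such that each $\Sigma_b=u(\mathcal S_b)$ is birational to $\mathcal S_b$ and to an abelian surface.*

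*Proof.* For a general cubic, the variety of lines is covered by Lagrangian surfaces birational to abelian surfaces. They come from hyperplane sections with three nodes [AV, §1].

Let $x\in X(\mathbb C)$ be generic over $\overline{\mathbb Q}$. The variety of pairs (cubic, line on it) is irreducible, and the Hilbert scheme is proper. So $x$ lies on a component $\Sigma$ of the limit of a flat one-parameter family of such surfaces.

In a projective degeneration over a curve, the plurigenera of each component of the special fibre are at most those of the general fibre [Ta, Theorem 1.2]. So all plurigenera of a resolution of $\Sigma$ are at most $1$. Moreover, $\int\sigma\wedge\bar\sigma$ vanishes on the limit cycle and is nonnegative on each component. So $\Sigma$ is Lagrangian.

Spread out a resolution of $\Sigma$ to a family $\mathcal S\to M$ over $\overline{\mathbb Q}$. The map $u$ is dominant because $x$ is generic. The form $u^*\sigma$ vanishes on the fibres. Contracting it with tangent vectors of $M$ therefore gives holomorphic $1$-forms on each fibre.

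Since $\sigma$ is nondegenerate and $u$ is dominant, these forms span the cotangent space at a general point of a general fibre. Such a fibre thus has $p_g\ge1$, irregularity at least $2$, and Kodaira dimension $0$. By the classification of surfaces, it is birational to an abelian surface. Now shrink $M$. ∎

*Proof of Theorem 2(a).* Take $g=\Psi^s$ as in §6, with $X'\subset X^\circ$. Invariance of $\Sigma_b$ under $g$ is a constructible condition on $b$. After shrinking $M$, either all the $\Sigma_b$ are invariant or none is.

Choose $y$ as in Proposition 10, in the image of the open set where $u$ is a submersion and is an immersion on the fibre. Then $y\in\Sigma_b$ for a corresponding algebraic point $b$. By Lemma 11, none of the varieties $W$ in Proposition 10 is a hypersurface.

Suppose all the surfaces were invariant. Those parametrized by a general curve through $b$ would sweep out an irreducible invariant hypersurface through $y$. We have just excluded this.

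So $\Sigma_b$ is not invariant. The irreducible closure $W$ of $\bigcup_j g^j(\Sigma_b)$ then has dimension at least $3$, and hence $W=X$.

Abelian varieties are potentially dense [HT, Proposition 3.1]. Choose a number field over which $X$ and $\Sigma_b$ are defined and $\Sigma_b$ has dense rational points. Rational points over this field are dense in every $g^j(\Sigma_b)$, and therefore in $X$. ∎

*Proof of Theorem 2(b).* For $Y$ in a nonempty Zariski open set, the following hold [Am1], [ABR, §3]:

- $S=X\setminus X^\circ$ is an irreducible surface with $\int_S\sigma\wedge\bar\sigma\ne0$;
- the graph of $\Psi$ acts on $H^4(X,\mathbb Q)$ with eigenvalues $31$, $-14$ and $4$.

Take $y$ as in Proposition 10, with $X'\subset X^\circ$, and let $Z$ be the closure of its $g$-orbit. Then $\deg(g|_Z)=16^s$, so $Z$ is not a point. It is not a curve, because $g^*h=7^sh$ would give $\deg(g|_Z)\le7^s$. It is not a hypersurface, by Lemma 11.

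Suppose $Z$ is a surface. If $\sigma|_Z\ne0$, then $\deg(g|_Z)=4^s$. So $Z$ is Lagrangian, and so are the surfaces $Z_i=\overline{\Psi^i(Z)}$, $i\in\mathbb Z/s$. Each map $Z_i\dashrightarrow Z_{i+1}$ must have degree $16$. Hence
$$\Psi^*[Z_{i+1}]=[Z_i]+a_i[S]$$
for some integers $a_i$.

Since $\Psi^*\sigma=-2\sigma$, the projection formula on a resolution of $\Psi$ gives
$$\Psi^*[Z_{i+1}]\cdot\sigma\bar\sigma=4\,[Z_{i+1}]\cdot\sigma\bar\sigma=0.$$
So $a_i=0$ for all $i$. Then $(\Psi^*)^s[Z]=[Z]$, which contradicts the list of eigenvalues. Therefore $Z=X$. ∎
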